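\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,framed}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbf E}}
\newcommand{\cube}{\{-1,1\}^n}
\newcommand{\wto}{\widetilde O}
\newcommand{\scan}{\textsc{Scan}}
\newcommand{\score}{\textsc{Score}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\Dyes}{\mathcal D_{\mathrm{yes}}}
\newcommand{\Dno}{\mathcal D_{\mathrm{no}}}
\newcommand{\LR}{\mathrm{LR}}

\title{Boolean Unateness Testing in $r$ Rounds\\
Takes $\widetilde\Theta\big(n^{(4r-1)/(6r-2)}\big)$ Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how the query complexity of testing unateness of Boolean functions depends on the number of rounds of adaptivity. For every fixed $r\ge1$ and every sufficiently small constant $\eps$, testing in $r$ rounds with two-sided error takes $\widetilde\Theta(n^{(4r-1)/(6r-2)})$ queries. One-sided error costs exactly one more round. The exponents $3/4,\,7/10,\,11/16,\ldots$ decrease strictly to $2/3$, the exponent for unrestricted testers \cite{CWX17a,CW19}. Thus every additional round saves a polynomial factor, and no constant number of rounds matches full adaptivity. In particular, the two-round $\wto(n^{3/4})$-query tester of Chen, Waingarten and Xie \cite{CWX17b} is optimal among one-sided testers with two rounds. The lower bound uses a new family of \emph{layered} random DNFs, whose variables come in $r$ classes that can only be uncovered one per round.
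\end{abstract}

\section{Introduction}

A function $f\colon\cube\to\{-1,1\}$ is \emph{unate} if negating some of its variables makes it monotone. A tester for unateness queries $f$ and must distinguish unate functions from functions that are $\eps$-far from unate. It is \emph{one-sided} if it never rejects a unate function. The problem was posed, together with monotonicity testing, in \cite{GGLRS00}, which gave an $O(n^{3/2}/\eps)$-query tester. Nearly linear bounds followed \cite{KS16,CS16,BCPRS17}, and these are optimal for non-adaptive one-sided testers \cite{CWX17a,BCPRS17b}.

Chen, Waingarten and Xie \cite{CWX17b} showed that adaptivity helps. Their one-sided tester makes $\wto(n^{3/4}/\eps^2)$ queries, and they observed that it needs only two \emph{rounds}, that is, two batches of queries. Chen and Waingarten \cite{CW19} then reached $\wto(n^{2/3}/\eps^2)$ queries, matching the $\widetilde\Omega(n^{2/3})$ lower bound of \cite{CWX17a}. Their tester runs a long sequence of binary searches, each depending on the previous ones. These results leave open how much adaptivity is really needed. To our knowledge, no lower bound above $n^{2/3}$ had been published for any class of testers other than the non-adaptive one-sided ones, and no constant-round tester had improved on the exponent $3/4$.

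Rounds of adaptivity were introduced to property testing by Canonne and Gur \cite{CG17}. They separated $r$ rounds from $r+1$ using a different property for each $r$, and asked whether a single property can separate all consecutive levels (their Open Problem~1). Ben-Eliezer and Canonne \cite{BC18} obtained a hierarchy with infinitely many levels for an order-pattern property of real sequences. For Boolean monotonicity there is no such polynomial hierarchy: $\wto(\sqrt n)$ non-adaptive queries suffice \cite{KMS15}, and $n^{1/2-c}$ adaptive queries are needed for every $c>0$ and small enough $\eps$ \cite{CCCPS25}.

\paragraph{Our Contribution.} We find the exponent of unateness testing for every number of rounds and both kinds of error. Let
\[
Q_r=n^{\frac{4r-1}{6r-2}}=n^{\frac23+\frac1{18r-6}}.
\]

\begin{theorem}[Upper bound]\label{thm:upper}
For all $r\ge1$ and $\eps>0$, unateness has an $r$-round tester and a one-sided $(r+1)$-round tester, each making $\wto(Q_r/\eps^2)$ queries. The hidden factor is polynomial in $\log(n/\eps)$ and does not depend on $r$.
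\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
Let $\eps_0=10^{-5}$ and fix $r\ge1$. Every $r$-round $\eps_0$-tester for unateness, and every one-sided $(r+1)$-round $\eps_0$-tester, makes $\Omega(Q_r/\log^{r+2}n)$ queries.
\end{theorem}

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c||c|c|c|c|c|c|}
\hline
Rounds & $1$ & $2$ & $3$ & $4$ & $r\ge2$ & unrestricted\\
\hline\hline
Two-sided & $3/4$ & $7/10$ & $11/16$ & $15/22$ & $\frac{4r-1}{6r-2}$ & $2/3$\\
\hline
One-sided & $1$ & $3/4$ & $7/10$ & $11/16$ & $\frac{4r-5}{6r-8}$ & $2/3$\\
\hline
\end{tabular}
\caption{The exponent of $n$ for small constant $\eps$. The last column, the entry $1$, and the one-sided two-round upper bound are from the works cited above.}
\end{table}

Unateness is therefore a single natural property that separates all consecutive levels of adaptivity by polynomial factors, as asked in \cite{CG17}. The case $r=1$ shows that the tester of \cite{CWX17b} is optimal in its class. Taking $r=\lceil\log n/\log\log n\rceil$ in Theorem~\ref{thm:upper} recovers the bound of \cite{CW19} with few rounds. We do not claim that the dependence on $\eps$ or the logarithmic factors are optimal.

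\subsection{Removing variables versus hiding them}

\paragraph{The algorithm.} Suppose that $\Omega(n)$ directions each have a $\Theta(1/n)$ fraction of increasing edges and of decreasing edges. Suppose also that we hold a set of $b$ variables that is \emph{quiet}: $f$ is usually almost constant on the subcubes it spans. A random such subcube reveals one of these edges with probability about $b/n$. By the birthday paradox, $n/\sqrt b$ subcubes reveal two edges of opposite signs in one direction. Random sets of size $\sqrt n$ are quiet, which gives the bound of \cite{CWX17b}. The idea of \cite{CW19} is to make a larger set quiet by removing its influential variables.

We remove variables in bulk. Take a set of $b_r$ variables and a budget of $Q$ queries per round. If blocks of size $b_t$ are quiet, one round finds all variables of influence above $b_r/(Qb_t)$. Without them, blocks of size $b_{t+1}=b_tQ/b_r$ are quiet. Solving this recurrence with $b_1=\sqrt n$ and $Q=n/\sqrt{b_r}$ gives $Q=Q_r$.

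To carry this out for all functions, we estimate degree-one Fourier coefficients of random restrictions, which needs no adaptivity. (That restrictions move Fourier weight to degree one is used, for example, in \cite{EKLM22}.) Our progress measures are convex in these coefficients, so removing a variable can only improve them. This lets us compare the algorithm's random set with fixed \emph{pools} of variables. As in \cite{CWX17b}, a directed isoperimetric inequality then bounds a sum of \emph{scores}.

\paragraph{The lower bound.} We start from the use of Talagrand's random DNFs in \cite{BB16,CWX17a}. In the unateness construction of \cite{CWX17a}, hidden \emph{control} variables select a cell, and inside the cell $f$ depends on one hidden \emph{data} variable. We split the control variables into $r$ classes, where class $t$ has influence about $1/b_t$. In round $t$ the algorithm cannot yet tell class $t$ from the data variables. So it cannot flip many more than $b_t$ unknown variables and stay in a cell.

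A single DNF presents an obstacle. An algorithm may steer to a point that is expected to satisfy many terms but satisfies none, and there one flip reveals the class of a variable. Forbidding such points by a sharp threshold would leak the same information. Instead we superimpose $r+1$ independent DNFs of increasing steepness. Layer $t$ is still unexplored in round $t$. It blocks the dangerous points, and in doing so it conceals layer $t+1$. Drawing the terms from a Poisson process gives exact likelihoods, so we can change the role of one variable at a time.

\paragraph{Organization.} Section~\ref{sec:scan} describes our subroutine and Section~\ref{sec:scores} defines the scores. Section~\ref{sec:alg} proves Theorem~\ref{thm:upper} assuming Lemma~\ref{lem:score}, which is proved in Section~\ref{sec:scoreproof}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower} assuming Lemma~\ref{lem:overlap}, which is proved in Section~\ref{sec:overlap}.

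\section{Preliminaries}

The distance between two functions is the fraction of points where they differ. An $\eps$-tester accepts unate functions, and rejects functions at distance at least $\eps$ from all unate functions, each with probability at least $2/3$. An \emph{$r$-round} algorithm asks $r$ batches of queries, each chosen from its coins and the answers to earlier batches. (In \cite{CG17} this is called $(r-1)$-round-adaptive.)

Let $\partial_if(x)=(f(x^{i\to1})-f(x^{i\to-1}))/2$. The edge in direction $i$ at $x$ has \emph{sign} $\xi\in\{-1,1\}$ if $\partial_if(x)=\xi$. A Boolean function is unate if and only if no direction has edges of both signs. The total influence is $I[f]=\sum_{A\subseteq[n]}\hat f(A)^2|A|$. We write $z_+=\max\{z,0\}$. We write $B\subseteq_\gamma W$ when $B$ contains each element of $W$ independently with probability $\gamma$. Throughout, $n$ is sufficiently large, $\Lambda=\lceil\log_2n\rceil$, and
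\begin{equation}\label{eq:params}
\rho=n^{1/(6r-2)},\qquad b_t=\sqrt n\,\rho^{t-1},\qquad Q=Q_r.
\qquad\text{Then } Q=\rho b_r\text{ and }Q^2b_r=n^2.
\end{equation}

We use the following results. The first is from \cite{KMS15}, with a logarithmic factor removed in \cite[Theorem 2.7]{PRW20}.

\begin{theorem}[Robust directed Talagrand inequality]\label{thm:kms}
Let $h\colon\cube\to\{-1,1\}$ be $\eps$-far from monotone. Assign each edge of sign $-1$ to one of its endpoints, arbitrarily, and let $d(x)$ count the edges assigned to $x$. Then $\E_x\sqrt{d(x)}=\Omega(\eps)$.
\end{theorem}

\begin{lemma}\label{lem:known}
There are non-adaptive one-sided algorithms that reject with probability at least $2/3$
\begin{enumerate}
\item[(a)] every $f$ that is $\eps$-far from unate, using $O((n/\eps)\log(n/\eps))$ queries \cite{CS16,BCPRS17};
\item[(b)] every $f$ with $I[f]>12\sqrt n$, using $\wto(\sqrt n)$ queries \cite[Section 2]{CWX17b}.
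\end{enumerate}
\end{lemma}

We also need a form of the Bollob\'as--Thomason argument \cite{BT87}.

\begin{lemma}\label{lem:thin}
Let $F$ be a non-increasing function from subsets of $W$ to $[0,1]$ with $\E_{S\subseteq_\eta W}F(S)\ge v\ge n^{-3}$. If $\eta'\le\eta/\Lambda^2$, then $B\subseteq_{\eta'}W$ satisfies $F(B)\ge v/2$ with probability $1-O(1/\Lambda)$.
\end{lemma}
\begin{proof}
We can couple $S$ so that it contains $\Lambda^2$ independent copies of $B$. Hence $\Pr[F(B)\ge v/2]^{\Lambda^2}\ge\Pr[F(S)\ge v/2]\ge v/2\ge n^{-3}/2$.
\end{proof}

In Sections~\ref{sec:scan}--\ref{sec:scoreproof} we assume $r\le\Lambda$, which loses nothing because $Q_\Lambda=O(n^{2/3})$. We also assume $\eps\ge\Lambda^2Q/n$, since otherwise Lemma~\ref{lem:known}(a) proves Theorem~\ref{thm:upper}. We set $q=\lceil\Lambda^{15}Q/\eps^2\rceil\le n^2$.

\section{Subcube scan}\label{sec:scan}

Let $C(B,x)$ be the subcube of points that agree with $x$ outside $B$, and let $c_i(B,x)$ be the average of $\partial_if$ over it. This number does not depend on whether $i\in B$. For $i\in B$ it equals the average of $f(z)z_i$ over the subcube. Parseval's identity gives
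\begin{equation}\label{eq:parseval}
\sum_{i\in B}c_i(B,x)^2\le1,\qquad
\E_x\big[c_i(B,x)^2\big]=\sum_{A\ni i,\ A\cap B\subseteq\{i\}}\hat f(A)^2 .
\end{equation}

\begin{figure}[h]
\begin{framed}
\noindent Subroutine $\scan(W)$, for $W\subseteq[n]$

\smallskip\noindent
For every \emph{rate} $\gamma\in\{1,\frac12,\ldots,2^{-\Lambda}\}$ and every power of two $\tau\in[q^{-1/2},1]$, perform $\lceil q\tau^2\rceil$ independent \emph{trials}:
\begin{enumerate}
\item Draw $B\subseteq_\gamma W$ and a uniform point $x$. Query $\lceil400\Lambda/\tau^2\rceil$ uniform points $z\in C(B,x)$.
\item For each $i\in B$, let $\tilde c_i$ be the empirical mean of $f(z)z_i$. If $|\tilde c_i|\ge\tau/2$, give $i$ the \emph{label} $\mathrm{sign}(\tilde c_i)$.
\end{enumerate}
\end{framed}
\caption{The subcube scan. It is non-adaptive and makes $O(q\Lambda^3)$ queries.}
\end{figure}

A trial \emph{$\xi$-exposes} $i$ if $i\in B$ and $\xi c_i(B,x)\ge\tau$. By Hoeffding's inequality, with probability $1-o(1)$ every estimate in our algorithm is within $\tau/4$ of $c_i(B,x)$. We assume this from now on. Then a $\xi$-exposed variable gets the label $\xi$. Conversely, if a trial gives $i$ the label $\xi$, then at least a $\tau/4$ fraction of the direction-$i$ edges of its subcube have sign $\xi$.

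We measure how easily $i$ is exposed by
\[
\Phi_i^\xi(B)=\E_x\big[(\xi c_i(B,x)-\tfrac14)_+\big]\qquad\text{and}\qquad
\Psi_i^\xi(B)=\E_x\big[(\xi c_i(B,x))_+^2\big].
\]
We have $0\le\Phi_i^\xi\le\Psi_i^\xi\le1$. By Jensen's inequality, \emph{both are non-increasing in $B$}.

\begin{lemma}\label{lem:scan}
Fix $H\subseteq W$, a sign $\xi$ and a rate $\gamma$. Each statement below holds for $\scan(W)$ with probability at least $1-n^{-10}$.
\begin{enumerate}
\item[(a)] If $\E_{B\subseteq_\gamma W}\Psi_i^\xi(B)\ge v$ for all $i\in H$, and $qv\min\{1,\gamma|H|\}\ge\Lambda^3$, then some $i\in H$ is $\xi$-exposed.
\item[(b)] If $\E_{B\subseteq_\gamma W}\Phi_i^\xi(B)\ge v$ for all $i\in H$, and $\kappa:=qv\gamma|H|\ge\Lambda^3$, then at least $\min\{|H|/2,\kappa/1024\}$ variables of $H$ are $\xi$-exposed.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Shrink $H$ so that $|H|\le1/\gamma$; the hypothesis is preserved. Every $z\le1$ satisfies $z_+^2\le4/q+4\sum_\tau\tau^2\mathbf 1[z\ge\tau]$, and $qv\ge8$. So the trials of rate $\gamma$ produce at least $qv\gamma|H|/8\ge\Lambda^3/8$ $\xi$-exposures in $H$ in expectation. A trial has $|B\cap H|>\Lambda$ with probability at most $1/\Lambda!$, so such trials contribute $o(1)$. The probabilities that the individual trials $\xi$-expose some $i\in H$ therefore sum to at least $\Lambda^2/9$. The trials are independent, and the claim follows.

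(b) Consider the at least $q/16$ trials with rate $\gamma$ and $\tau=1/4$. Each $\xi$-exposes any given $i\in H$ with probability at least $\gamma v$, and exposes at most $16$ variables by \eqref{eq:parseval}. While fewer than half of $H$ are exposed, a trial thus exposes a new one with probability at least $\gamma v|H|/32$. Apply the Chernoff bound.
\end{proof}

\section{Scores}\label{sec:scores}

Let $\sigma_j=2^{-j}$, and let $J$ satisfy $Q/(2n)<\sigma_J\le Q/n$. For each \emph{scale} $j\in\{0,\ldots,J\}$ we define pools of variables $P_{j,t}$ and families of sets $\cA_{j,t}$. They depend only on $f$ and are used only in the analysis. Put $P_{j,1}=[n]$ and $\cA_{j,0}=2^{[n]}$. For $1\le t<r$, put
\begin{align*}
\cA_{j,t}&=\big\{A\in\cA_{j,t-1}:|A\cap P_{j,t}|\le n/(\sigma_jb_t)\big\},\\
P_{j,t+1}&=\Big\{i\in P_{j,t}:\textstyle\sum_{A\in\cA_{j,t},\,A\ni i}\hat f(A)^2\le1/b_{t+1}\Big\}.
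\end{align*}
Let $\cS_j$ be the distribution of $S'\cup S''$, where $S'\subseteq_{\sigma_jb_r/n}P_{j,r}$ and $S''\subseteq_{\sigma_j/\sqrt n}[n]$ are independent.

\begin{definition}[Scores]
For a variable $i$ and a sign $\xi$, let
\[
\score_{i,j}^\xi=\sigma_j\min_{j\le j'\le J}\ \E_{S\sim\cS_{j'}}\Phi_i^\xi(S)\quad(j<J),
\qquad
\score_{i,J}^\xi=\sigma_J\E_{S\sim\cS_J}\Psi_i^\xi(S),
\]
and $\score_i^\xi=\max_j\score_{i,j}^\xi$.
\end{definition}

\subsection{Plan for the proof of Theorem~\ref{thm:upper}}

We run the algorithm of Lemma~\ref{lem:known}(b) alongside our first round. It remains to reject functions with $I[f]\le12\sqrt n$ that are far from unate. For these we use the following lemma, whose proof is deferred to Section~\ref{sec:scoreproof}.

\begin{lemma}\label{lem:score}
If $f$ is $\eps$-far from unate and $I[f]\le12\sqrt n$, then
\[
\sum_{i=1}^n\min\{\score_i^+,\score_i^-\}=\Omega(\eps^2/\Lambda^3).
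\]
\end{lemma}

\section{Main algorithm and its analysis}\label{sec:alg}

\begin{figure}[h]
\begin{framed}
\noindent Do the following in parallel, and independently, for every $u\in\{1,\frac12,\ldots,2^{-\Lambda}\}$:
\begin{enumerate}
\item Draw $U\subseteq_u[n]$ and set $U_1=U$.
\item In round $t=1,\ldots,r-1$, run $\scan(U_t)$. Let $U_{t+1}$ consist of the variables of $U_t$ that it does not label.
\item In round $r$, run $\scan(U_r)$ twice and $\scan(U)$ once.
\end{enumerate}
Reject if some variable has received both labels, and accept otherwise.
\end{framed}
\caption{The $r$-round tester. It makes $O(q\Lambda^5)=\wto(Q/\eps^2)$ queries.}
\end{figure}

Since labels are witnessed by edges, a unate function is accepted with probability $1-o(1)$. For the one-sided tester we add one round. Pick a variable $i$ with both labels, and a trial that produced each label. Query $q$ random direction-$i$ edges in each of the two subcubes, and reject only if both signs appear. As $\tau\ge q^{-1/2}$, they appear with probability $1-o(1)$.

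So it suffices to show that, under the hypotheses of Lemma~\ref{lem:score}, some variable gets both labels with probability $1-o(1)$.

\subsection{Preparation: Bucketing scores}

Discard the variables whose smaller score is below $n^{-3}$. Group the others by the two scales that attain their scores and by the dyadic range of the smaller score. There are $O(\Lambda^3)$ groups. By Lemma~\ref{lem:score}, there are scales $j^+,j^-$, a number $m\ge n^{-3}$ and a set $G$ of $N$ variables such that $Nm\ge\eps^2/\Lambda^7$ and $\score^\xi_{i,j^\xi}\ge m$ for all $i\in G$ and both $\xi$. Since $N\le n$,
\begin{equation}\label{eq:budget}
qNm\ge\Lambda^8Q\qquad\text{and}\qquad qm/\sigma_J\ge\Lambda^8 .
\end{equation}
Write $\sigma^\xi=\sigma_{j^\xi}$ and $j=\max\{j^+,j^-\}$. Let $F_i^\xi$ denote $\Phi_i^\xi$ if $j^\xi<J$, and $\Psi_i^\xi$ if $j^\xi=J$. Then
\begin{equation}\label{eq:ideal}
\E_{S\sim\cS_{j'}}F_i^\xi(S)\ge m/\sigma^\xi\qquad\text{for all $i\in G$ and $j^\xi\le j'\le J$.}
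\end{equation}
We analyze a single value of $u$, chosen as follows.
\begin{itemize}
\item \emph{Case 1:} $m\ge\eps^2/(\Lambda^{11}Q)$. Let $u$ be the least power of two that is at least $\min\{1,\Lambda/N\}$.
\item \emph{Case 2:} $m<\eps^2/(\Lambda^{11}Q)$. Let $u$ be the largest power of two that is at most $\sigma_jb_r/(\Lambda^2n)$. By \eqref{eq:params}, $u\ge1/(4\Lambda^2Q)$. Also $N\ge\Lambda^4Q$.
\end{itemize}
In both cases $u=1$ or $Nu\ge\Lambda$. Let $\gamma^\xi$ be the largest power of two that is at most $\min\{1,\sigma^\xi/(\Lambda^2u\sqrt n)\}$. It is at least $1/n$, so it is one of the rates of $\scan$.

\subsection{Preparation: Informative variables}

\begin{definition}[Informative variables]
A variable $i\in G$ is \emph{informative} if, for both signs $\xi$,
\begin{enumerate}
\item[(i)] $\E_{B\subseteq_{\gamma^\xi}U}F_i^\xi(B)\ge m/(4\sigma^\xi)$, and
\item[(ii)] in Case 2, also $F_i^\xi(U\cap P_{j,r})\ge m/(2\sigma^\xi)$.
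\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:inform}
With probability $1-o(1)$, the set $U$ contains at least $Nu/3$ informative variables.
\end{lemma}
\begin{proof}
By monotonicity, \eqref{eq:ideal} remains true with $S$ replaced by $S'$ or by $S''$. Lemma~\ref{lem:thin}, applied to $S'$ at scale $j$, shows that (ii) fails with probability $O(1/\Lambda)$. Applied to $S''$ at scale $j^\xi$, it shows that $F_i^\xi(B)\ge m/(2\sigma^\xi)$ with probability $1-O(1/\Lambda)$ over $U$ and $B\subseteq_{\gamma^\xi}U$. By Markov's inequality, (i) fails with probability $O(1/\Lambda)$ over $U$.

Neither condition depends on whether $i\in U$. So in expectation only $O(Nu/\Lambda)$ variables of $G\cap U$ are not informative. Finally, $|G\cap U|\ge Nu/2$ with probability $1-o(1)$.
\end{proof}

We assume the conclusion of Lemma~\ref{lem:inform} below.

\subsection{Case 1: $m\ge\eps^2/(\Lambda^{11}Q)$}

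Take an informative $i\in U$ and either sign $\xi$, and put $v=m/(4\sigma^\xi)$. Using $u\le2\Lambda/N$ and \eqref{eq:budget},
\[
qv\gamma^\xi\ge\min\Big\{\frac{qm}4,\ \frac{qNm}{16\Lambda^3\sqrt n}\Big\}\ge\Lambda^3 .
\]
Since $F_i^\xi\le\Psi_i^\xi$, Lemma~\ref{lem:scan}(a) with $H=\{i\}$ shows that $\scan(U)$ gives $i$ both labels.

\subsection{Case 2: $m<\eps^2/(\Lambda^{11}Q)$}

We first show that the algorithm keeps up with the pools.

\begin{lemma}\label{lem:pool}
With probability $1-o(1)$, we have $U_t\subseteq P_{j,t}$ for all $t\le r$.
\end{lemma}
\begin{proof}
For $t<r$, choose a rate $\gamma_t$ with $10\Lambda b_r/b_t\le1/\gamma_t\le20\Lambda b_r/b_t$. For $A\in\cA_{j,t}$, the size of $A\cap P_{j,t}\cap U$ is binomial with mean at most $b_r/b_t$. It exceeds $1/\gamma_t$ with probability at most $2^{-1/\gamma_t}\le n^{-10}$. By Markov's inequality and a union bound, the following holds with probability $1-o(1)$ for all $t<r$ and $i\in P_{j,t}\setminus P_{j,t+1}$: the sets $A\ni i$ with $|A\cap P_{j,t}\cap U|\le1/\gamma_t$ carry Fourier weight at least $1/(2b_{t+1})$.

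Suppose inductively that $U_t\subseteq P_{j,t}$, and let $i\in U_t\setminus P_{j,t+1}$. By \eqref{eq:parseval},
\[
\E_{B\subseteq_{\gamma_t}U_t}\big[\Psi_i^+(B)+\Psi_i^-(B)\big]
=\sum_{A\ni i}\hat f(A)^2(1-\gamma_t)^{|A\cap U_t\setminus\{i\}|}\ge\frac1{8b_{t+1}} .
\]
For one of the signs, Lemma~\ref{lem:scan}(a) applies with $H=\{i\}$ and $v=1/(16b_{t+1})$, because $qv\gamma_t\ge q/(320\Lambda Q)\ge\Lambda^3$. So $i\notin U_{t+1}$, except with probability $n^{-10}$.
\end{proof}

Either at least $Nu/6$ informative variables of $U$ were removed, or at least $Nu/6$ remain in $U_r$.

\paragraph{Many were removed.} Then there are a sign $\xi$ and a set $H$ of at least $Nu/12$ informative variables that have the label $-\xi$ before round $r$. With $v=m/(4\sigma^\xi)$,
\[
qv\gamma^\xi|H|\ge\frac{qNm}{48}\min\Big\{u,\ \frac1{2\Lambda^2\sqrt n}\Big\}\ge\frac{qNm}{192\Lambda^2Q}\ge\Lambda^3 .
\]
If $j^\xi<J$, apply Lemma~\ref{lem:scan}(b) to the $\scan(U)$ of round $r$. If $j^\xi=J$, then also $qv\ge\Lambda^3$ by \eqref{eq:budget}, and we apply Lemma~\ref{lem:scan}(a). Either way, some variable of $H$ gets the label $\xi$.

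\paragraph{Many remain.} Let $G'$ be the set of informative variables in $U_r$. Lemma~\ref{lem:pool}, condition (ii) and monotonicity give $F_i^\xi(U_r)\ge m/(2\sigma^\xi)$ for $i\in G'$. We use the rate $\gamma=1$, and assume by symmetry that $j=j^-$.

Let $H\subseteq G'$ be the set of variables labeled $-1$ by the first $\scan(U_r)$. If $j=J$, then $H=G'$, by \eqref{eq:budget} and Lemma~\ref{lem:scan}(a) applied to each variable. If $j<J$, then Lemma~\ref{lem:scan}(b) applies with
\[
\kappa\ge q\cdot\frac m{2\sigma_j}\cdot\frac{Nu}6\ge\frac{qNm\,b_r}{24\Lambda^2n}\ge\frac{\Lambda^6n}{24Q}.
\]
In both cases $|H|\ge N/(48\Lambda^2Q)$.

Now consider the second $\scan(U_r)$. If $j^+=J$, it labels any given variable of $H$ with $+1$, as before. If $j^+<J$, it labels some variable of $H$ with $+1$ by Lemma~\ref{lem:scan}(b), because $q(m/2)|H|\ge qNm/(96\Lambda^2Q)\ge\Lambda^3$. This proves Theorem~\ref{thm:upper}.

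\section{Proof of Lemma~\ref{lem:score}}\label{sec:scoreproof}

\subsection{Most points are persistent}

Let $g_j(x)=\E f(z)$, where $S\sim\cS_j$ and $z$ is uniform in $C(S,x)$.

\begin{lemma}\label{lem:persist}
For every scale $j$, we have $\E_x|f(x)-g_j(x)|\le12(r+1)\sigma_j$.
\end{lemma}
\begin{proof}
The left side equals $1-\E[fg_j]=\sum_A\hat f(A)^2\Pr[A\cap S\ne\emptyset]$. For $1\le t\le r$,
\[
\sum_{A\in\cA_{j,t-1}}\hat f(A)^2|A\cap P_{j,t}|\le12n/b_t .
\]
For $t=1$ this is the bound on $I[f]$, and for $t>1$ it follows from the definition of $P_{j,t}$. Hence each of the $r-1$ families $\cA_{j,t-1}\setminus\cA_{j,t}$ has Fourier weight at most $12\sigma_j$. For $A\in\cA_{j,r-1}$ we use $\Pr[A\cap S\ne\emptyset]\le\sigma_jb_r|A\cap P_{j,r}|/n+\sigma_j|A|/\sqrt n$, which contributes at most $24\sigma_j$ in total.
\end{proof}

The \emph{level} of $x$ is the least $j\le J$ such that $|f(x)-g_{j'}(x)|<1/2$ for all $j\le j'\le J$. It is $J+1$ if there is no such $j$. By Lemma~\ref{lem:persist} and Markov's inequality, the points of level $j\le J$ have measure $O(r\sigma_j)$. The points of level $J+1$ have measure $O(r\sigma_J)$, which is at most $\eps/2$.

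The event $i\in S$ is independent of $c_i(S,x)$, so
\begin{equation}\label{eq:deriv}
\partial_ig_j(x)=\Pr_{S\sim\cS_j}[i\notin S]\cdot\E_{S\sim\cS_j}c_i(S,x).
\end{equation}

\subsection{Finishing the proof of Lemma~\ref{lem:score}}

Let $\xi_i$ be the sign with the smaller score for $i$, and let $\Sigma=\sum_i\score_i^{\xi_i}$. Following the level-set method of \cite{BRY14}, draw $\theta$ uniformly from $[-\frac12,\frac12]$. Let $h_\theta(x)=1$ if $g_J(x)\ge\theta$, and $h_\theta(x)=-1$ otherwise. Then $h_\theta=f$ on all points of level at most $J$, so $h_\theta$ is $\eps/2$-far from unate.

Assign each direction-$i$ edge of sign $\xi_i$ in $h_\theta$ to an endpoint of larger level, breaking ties arbitrarily. Let $d_\theta(x)$ count the edges assigned to $x$. Theorem~\ref{thm:kms}, applied after negating the variables with $\xi_i=1$, gives $\E_{\theta,x}\sqrt{d_\theta(x)}=\Omega(\eps)$. We bound the contribution of each level.

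Suppose a direction-$i$ edge is assigned to a point $x$ of level $j\le J$. Both endpoints have level at most $j$, so $\xi_i\partial_ig_{j'}(x)>1/2$ for all $j\le j'\le J$. By \eqref{eq:deriv} and convexity, $\E_{S\sim\cS_{j'}}(\xi_ic_i(S,x)-\frac14)_+\ge\frac14$. Such points $x$ therefore have measure at most $4\,\score_{i,j}^{\xi_i}/\sigma_j$; for $j=J$ we use $\Phi\le\Psi$ here. By Cauchy--Schwarz, level $j$ contributes at most
\[
\sqrt{O(r\sigma_j)\cdot4\Sigma/\sigma_j}=O(\sqrt{r\Sigma}).
\]

For level $J+1$, let $\delta_i(x)=(\xi_i\partial_ig_J(x))_+$, and let $\|\delta(x)\|$ be the Euclidean norm of this vector. A direction-$i$ edge can be assigned to $x$ only if $|g_J(x)-\theta|\le2\delta_i(x)$. Hence
\[
\E_\theta\sqrt{d_\theta(x)}\le\int_{-2}^{2}\min\Big\{\sqrt n,\ \frac{2\|\delta(x)\|}{|w|}\Big\}\,dw\le2n^{-3/2}+O(\Lambda)\,\|\delta(x)\| .
\]
By \eqref{eq:deriv} and convexity, $\E_x\|\delta(x)\|^2\le\Sigma/\sigma_J$. By Cauchy--Schwarz again, this level contributes at most $2n^{-3/2}+O(\Lambda\sqrt{r\Sigma})$.

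Summing over the levels gives $\eps=O(\Lambda\sqrt{r\Sigma})$. Since $r\le\Lambda$, the lemma follows.\qed

\section{The lower bound}\label{sec:lower}

From now on $r$ is fixed, and implied constants may depend on it. Let $L=\lceil20\ln n\rceil$. Define
\[
D_k=(4L)^{k-1},\qquad D=D_{r+1},\qquad h_1=\ln L,\qquad h_{k+1}=h_k+\frac1{2D_k},
\]
and note that $D_k(h_{r+1}-h_k)\le1$ for $k\le r+1$. We consider deterministic algorithms with at most $r+1$ rounds and at most $q$ queries, where now $q=Q/(DL^2)$. All estimates are uniform over such algorithms.

\subsection{Layered random DNFs}

Each variable $i$ independently receives a \emph{role} and a uniform \emph{orientation} $a_i\in\{-1,1\}$. With probability $1/2$ it is a \emph{data} variable, and we set $s_i=0$. Otherwise it is a \emph{control} variable of a uniform \emph{class} $t\in[r]$, and we set $s_i=1/b_t$. A point $x$ \emph{satisfies} a term $T\subseteq[n]$ if $x_i=a_i$ for all $i\in T$. For $k\in[r+1]$, give $T$ the weight
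\[
\mu_k(T)=Le^{-D_kh_k}\prod_{i\in T}\big(e^{D_ks_i}-e^{-D_ks_i}\big)\prod_{i\notin T}e^{-D_ks_i}.
\]
Only sets of control variables have positive weight. Let $\ell(x)=\sum_is_ia_ix_i$ and $s(x,y)=\sum_{i:x_i\ne y_i}s_i$. Multiplying out,
\begin{align}
\mu_k\{T:x\text{ satisfies }T\}&=\lambda_k(x):=Le^{D_k(\ell(x)-h_k)},\notag\\
\mu_k\{T:x\text{ and }y\text{ satisfy }T\}&=\sqrt{\lambda_k(x)\lambda_k(y)}\;e^{-D_ks(x,y)}.\label{eq:pair}
\end{align}

Let $\Omega$ be the space of tuples $\omega=(k,\theta,T,z,\xi)$, consisting of a \emph{layer} $k\in[r+1]$, a \emph{time} $\theta\in[0,1]$, a term $T$, a \emph{key} $z\in[2n]$ and a sign $\xi$. Let $\mu$ be the measure that has weight $\mu_k(T)$ on $(k,T)$ and is uniform on $(\theta,z,\xi)$. Draw a Poisson process with intensity $\mu$, and call its points \emph{atoms}. A point $x$ satisfies $\omega$ if it satisfies its term. Set
\[
f(x)=\begin{cases}
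-1&\text{if $x$ satisfies no atom,}\\
g_\omega(x)&\text{if $x$ satisfies exactly one atom $\omega$,}\\
1&\text{if $x$ satisfies at least two atoms.}
\end{cases}
\]
If the key $z$ of $\omega$ is not a data variable, then $g_\omega$ is the constant $\xi$. If it is, then $g_\omega(x)=a_zx_z$ in the distribution $\Dyes$, and $g_\omega(x)=\xi x_z$ in the distribution $\Dno$.

Moving coordinates of $x$ toward $a$ only enlarges the set of satisfied atoms. So every function in $\Dyes$ is unate. The next lemma is proved in Appendix~\ref{app:far}.

\begin{lemma}\label{lem:far}
A function drawn from $\Dno$ is $\eps_0$-far from unate with probability at least $\eps_0$.
\end{lemma}

\subsection{Sweeps and overlaps}

Order $\Omega$ by decreasing layer, and within a layer by increasing time. We answer a query $y$ of round $t$ by a \emph{sweep}. It passes through layers $t,t-1,\ldots,1$ in this order, \emph{reports} the atoms that $y$ satisfies, and stops at the second one. The algorithm receives $-1$, $g_\omega(y)$ or $1$, according to whether zero, one or two atoms were reported. Let $R_y\subseteq\Omega$ be the set of tuples that $y$ satisfies and that the sweep reaches. Define the \emph{envelope}
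\[
\cE_c(y)=\{(k,\theta,T,z,\xi):y\text{ satisfies }T\text{ and }\theta\lambda_k(y)\le cL\},
\]
which has measure at most $c(r+1)L$.

A run is \emph{regular} if $R_y\subseteq\cE_3(y)$ for every query $y$. It is \emph{faithful} if every query with fewer than two reported atoms satisfies no unreported atom of any layer. In a faithful run, all answers are values of $f$.

\begin{lemma}\label{lem:regular}
Fix any weights $s_i\ge0$, orientations and set of data variables. The run is regular and faithful except with probability $n^{-18}$.
\end{lemma}
\begin{proof}
The queries of round $t$ are independent of the layers $k\ge t$. Let $y$ be one of them. If $\ell(y)\ge h_t$, then $\lambda_t(y)\ge L$. So the sweep reports two atoms of layer $t$ by time $L/\lambda_t(y)$, except with probability $(L+1)e^{-L}$. If $\ell(y)<h_t$, then $\lambda_k(y)\le eL$ for all $k$, so $R_y\subseteq\cE_3(y)$. In this case also $\lambda_k(y)\le Le^{-2L}$ for $k>t$, so $y$ satisfies an atom of a later layer with probability at most $rLe^{-2L}$. Take a union bound over the queries.
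\end{proof}

We may therefore analyze runs answered by sweeps. Call a variable \emph{idle} if it has $s_i=0$ but is not a data variable. Let $\E^{(i)}$ and $\Pr^{(i)}$ refer to the run on $\Dno$ in which $i$ is made idle and all other roles are random as before. Let $N_i$ count the atoms that are reported, during the first $r$ rounds, both to a query with $y_i=1$ and to a query with $y_i=-1$. The following is the main step, and is proved in Section~\ref{sec:overlap}.

\begin{lemma}[Overlap lemma]\label{lem:overlap}
$\sum_{i=1}^n\E^{(i)}[N_i]=O(DL^2qb_r)$.
\end{lemma}

\subsection{Two-sided testers}

Given the overlap lemma, we argue in the spirit of \cite{CWX17a}. A query \emph{lands in the cell} of $\omega$ if $\omega$ is the only atom reported to it. Let $F_\omega$ be the set of data variables on which the queries that have landed in this cell disagree. The cell is \emph{breached} once its key lies in $F_\omega$. Let $K$ be the set of keys of cells breached in the first $r$ rounds, and let $\bar K=n/(Lq)$.

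The \emph{skeleton} consists of the roles, the orientations of the control variables, and the layers, times and terms of all atoms. The \emph{trace} lists the answers, together with the key of each cell at the moment it is breached. Under $\Dno$, given the skeleton and the trace so far, the key of an unbreached cell is uniform on $[2n]\setminus F_\omega$. Hence
\begin{equation}\label{eq:key}
\text{it lies in any given set $S$ with conditional probability at most $|S|/n$.}
\end{equation}

\begin{lemma}\label{lem:keys}
Under $\Dno$, with probability $1-o(1)$, we have $|K|\le\bar K$ and the cells breached in the first $r$ rounds have distinct keys.
\end{lemma}
\begin{proof}
Compare the runs in which $i$ is a data variable and in which $i$ is idle. In both, the first answer in each cell is a fresh uniform bit. So we can couple them to agree until two queries that differ at $i$ land in a cell with key $i$. Thus $\Pr[i\in K]$ is at most the $\Pr^{(i)}$-probability that an atom counted by $N_i$ has key $i$. When $i$ is idle, the answers do not change if we redraw every non-data key uniformly among the at least $n$ non-data values. So this probability is at most $\E^{(i)}[N_i]/n$.

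By Lemma~\ref{lem:overlap} and \eqref{eq:params},
\[
\frac{\E|K|}{\bar K}=O\Big(\frac{DL^3q^2b_r}{n^2}\Big)=O(1/L).
\]
While at most $\bar K$ keys are known, \eqref{eq:key} shows that a query breaches a new cell with a known key with probability at most $\bar K/n$. Over all queries this sums to $1/L$.
\end{proof}

\begin{lemma}\label{lem:tv}
The answers of the first $r$ rounds under $\Dyes$ and under $\Dno$ have total variation distance $o(1)$.
\end{lemma}
\begin{proof}
Fix the skeleton, which has the same law in both cases, and a trace as in Lemma~\ref{lem:keys}. For each visited cell $\omega$, let $x^\omega$ be its first query and $v_\omega$ the answer. Given the data orientations, the probability of the trace is a product over cells.

A breached cell with key $z$ contributes $1/(4n)$ under $\Dno$, and $\mathbf 1[a_z=v_\omega x^\omega_z]/(2n)$ under $\Dyes$. The keys are distinct, so averaging over $(a_z)_{z\in K}$ makes these contributions equal and fixes those orientations. An unbreached cell contributes $\frac12(1-|F_\omega|/2n)$ under $\Dno$. Under $\Dyes$ it contributes $1+\beta_\omega$ times as much, where
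\[
\beta_\omega=\frac{v_\omega}{2n-|F_\omega|}\sum_{\text{data }z\notin F_\omega}a_zx^\omega_z\ \in\ [-\tfrac12,\tfrac12].
\]
Over the remaining orientations, $|\E\beta_\omega|\le\bar K/n$ and $\E\beta_\omega^2\le(\bar K^2+n)/n^2\le(\bar K+1)/n$. Using Jensen's inequality and $\ln(1+\beta)\ge\beta-\beta^2$, the ratio of the two probabilities is
\[
\E\prod_\omega(1+\beta_\omega)\ge\exp\big(-q(2\bar K+1)/n\big)=1-o(1).
\]
Such traces have total probability $1-o(1)$ under $\Dno$, which proves the lemma.
\end{proof}

Suppose an $r$-round $\eps_0$-tester makes at most a sufficiently small constant times $Q/\log^{r+2}n$ queries. Parallel repetition lowers its error to $\eps_0/4$ within $q$ queries. It then rejects $\Dyes$ with probability at most $\eps_0/4$, and $\Dno$ with probability at least $\eps_0/2$ by Lemma~\ref{lem:far}. After fixing its coins, this contradicts Lemmas~\ref{lem:regular} and~\ref{lem:tv}.

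\subsection{One-sided testers}

A one-sided tester must accept whenever its answers agree with some unate function. By Lemma~\ref{lem:far}, the rest of Theorem~\ref{thm:lower} follows from the next lemma.

\begin{lemma}
Under $\Dno$, with probability $1-o(1)$, the answers of all $r+1$ rounds agree with a unate function.
\end{lemma}
\begin{proof}
Fix the skeleton and a trace of the first $r$ rounds as in Lemma~\ref{lem:keys}. These determine the queries of round $r+1$ and the cells they land in. Consider a cell $\omega$ that was not breached in the first $r$ rounds, and in which $m_\omega\ge1$ queries land overall. Join two of these queries if they differ in at most $3\Lambda$ data variables outside $K$. Let $S_\omega$ be the set of data variables outside $K$ on which some joined pair differs. Passing to a spanning forest shows that $|S_\omega|\le3\Lambda m_\omega$. By \eqref{eq:key}, the probability that some such cell has its key in $S_\omega\cup K$ is at most $q(3\Lambda+\bar K)/n=o(1)$. Assume that none does, and that the run is faithful.

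Define $a'\in\cube$ as follows. On control variables, $a'_i=a_i$. For $z\in K$, let $a'_z$ be the sign of the atom whose cell revealed $z$. On the other data variables, $a'$ is uniformly random. We claim that, for some outcome, any two queries with $f(x)=1$ and $f(y)=-1$ have a coordinate $i$ with $x_i=a'_i\ne y_i$.

If $x$ and $y$ do not land in the same cell, then $x$ satisfies an atom that $y$ does not, and a control variable works. If they land in a cell breached in the first $r$ rounds, its key works. Otherwise they differ at the key of their cell, so they are not joined. Then the pair fails with probability at most $2^{-3\Lambda}$, and a union bound proves the claim.

Now take the function that equals $1$ exactly on the points reachable from a query with answer $1$ by moving coordinates toward $a'$. It is unate and agrees with all the answers.
\end{proof}

\section{Proof of Lemma~\ref{lem:overlap}}\label{sec:overlap}

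We first show that an idle variable looks like a variable of class $t$ until it has been flipped about $b_t$ times. We then show that variables of class $t$ are rarely flipped. Together these bound how often idle variables are flipped in round $t$.

\subsection{Changing the role of one variable}

Fix $i$ and the roles and orientations of all other variables. Let $\nu$ be the intensity when $i$ is idle. It lives on \emph{base} tuples, those with $i\notin T$. Write $d(\omega)=D_k$ for $\omega$ in layer $k$.

For $s>0$ and $\alpha\in\{-1,1\}$, let \emph{world} $(s,\alpha)$ be the experiment in which $i$ is a control variable with $s_i=s$ and $a_i=\alpha$. Deleting $i$ from the terms turns its atoms into two independent Poisson processes on base tuples. The \emph{plain} atoms have intensity $e^{-ds}\nu$. The \emph{marked} atoms have intensity $(e^{ds}-e^{-ds})\nu$, and only points with $y_i=\alpha$ can satisfy them.

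The \emph{record} of some initial rounds lists, for each query, the base tuples of the atoms reported to it. It determines the answers, in the same way in every world, and hence the next round's queries. For a record $\tau$ that can occur when $i$ is idle, let $R^+$ and $R^-$ be the unions of the idle regions $R_y$ over the queries with $y_i=1$ and with $y_i=-1$. Identifying $\tau$ with its set of atoms, define its \emph{overlap}
\[
X(\tau)=|\tau\cap R^+\cap R^-|+\nu(R^+\cap R^-).
\]
The first summand counts the atoms reported to both sides.

\begin{lemma}\label{lem:lr}
Fix $t\in[r]$ and $\alpha$, and let $\tau$ be the record of the first $t-1$ rounds when $i$ is idle. Except with probability $2n^{-18}$, if $X(\tau)\le b_t/(10D)$, then the density of $\tau$ in world $(1/b_t,\alpha)$ is at least $e^{-2}$ times its idle density.
\end{lemma}
\begin{proof}
When $i$ is idle, $\tau$ occurs exactly when the atoms in $R^+\cup R^-$ are those of $\tau$. In world $(s,\alpha)$, it occurs exactly when three conditions hold:
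\begin{itemize}
\item in $R^\alpha\setminus R^{-\alpha}$, the atoms of both kinds together are those of $\tau$;
\item in $R^{-\alpha}\setminus R^\alpha$, the plain atoms are those of $\tau$;
\item in $R^+\cap R^-$, the plain atoms are those of $\tau$, and there are no marked atoms.
\end{itemize}
The density of such an event is the product of the intensities at the listed atoms, times the probability that there are no others. (This is the multivariate Mecke equation; see \cite[Chapter 4]{LP17}.) So the likelihood ratio satisfies
\[
\ln\LR_{s,\alpha}(\tau)=s\!\!\sum_{\omega\in\tau\setminus R^{-\alpha}}\!\!d(\omega)-s\!\!\sum_{\omega\in\tau\cap R^{-\alpha}}\!\!d(\omega)
-\int_{R^\alpha}(e^{ds}-1)\,\mathrm d\nu-\int_{R^{-\alpha}\setminus R^\alpha}(e^{-ds}-1)\,\mathrm d\nu .
\]
Let $M=M^+-M^-$, where $M^\pm=\sum_{\omega\in\tau\setminus R^\mp}d(\omega)-\int_{R^\pm\setminus R^\mp}d(\omega)\,\mathrm d\nu$. For $Ds\le1$, the bounds $|e^x-1-x|\le x^2$ and $|e^x-1|\le2|x|$ on $[-1,1]$ give
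\begin{equation}\label{eq:lr}
\big|\ln\LR_{s,\alpha}(\tau)-\alpha sM\big|\le2DsX(\tau)+D^2s^2\nu(R^+\cup R^-).
\end{equation}

Take $s=1/b_t\le n^{-1/2}$. Except with probability $n^{-18}$ the run is regular. Then $\nu(R^+\cup R^-)=O(Lq)$, and so $LD^2s^2\nu(R^+\cup R^-)=o(1)$. The ratio $\LR_{Ls,-\alpha}$ has idle expectation at most $1$, so it is at most $e^L$ except with probability $e^{-L}$. If $X(\tau)\le b_t/(10D)$, then \eqref{eq:lr} for the world $(Ls,-\alpha)$ yields $\alpha sM\ge-1-\frac15-o(1)$. Now \eqref{eq:lr} for the world $(s,\alpha)$ gives $\ln\LR_{s,\alpha}(\tau)\ge-2$.
\end{proof}

\subsection{Variables of class $t$ are rarely flipped}

Fix a round $t\le r$. We define two quantities for each variable $i$. They make sense under any assignment of roles, and are determined before round $t$ is answered. Call an atom \emph{old} if it was reported before round $t$.
\begin{itemize}
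\item $\Gamma_{i,c}$ is the measure of the set of tuples that lie in $\cE_c(x)\cap\cE_c(y)$ for some queries $x,y$ of rounds $1,\ldots,t$ with $x_i\ne y_i$.
\item $V_i^\alpha$ counts the pairs $(y,\omega)$ such that $y$ is a query of round $t$ with $y_i=-\alpha$, the atom $\omega$ is one of the first two old atoms that $y$ satisfies, and every earlier-round query to which $\omega$ was reported has $i$th coordinate $\alpha$.
\end{itemize}

\begin{lemma}\label{lem:class}
Under $\Dno$, we have $\E\big[\sum_{i\text{ of class }t}(\Gamma_{i,6}+V_i^{a_i})\big]=O(L^2qb_t)$.
\end{lemma}
\begin{proof}
Fix all roles and orientations. Call a tuple \emph{spread} if it lies in the envelopes $\cE_6$ of two queries with $s(x,y)>L$. By \eqref{eq:pair}, two such envelopes intersect in measure at most $6(r+1)Le^{-L}$. So spread tuples contribute $o(1)$ to $\sum_is_i\Gamma_{i,6}$. If a tuple is not spread and lies in the envelopes of $m$ queries, the coordinates on which these queries disagree have total weight $\sum s_i\le mL$. Integrating,
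\[
\sum_is_i\Gamma_{i,6}\le L\sum_y\mu(\cE_6(y))+o(1)=O(L^2q).
\]
This bounds the first sum, since $s_i=1/b_t$ on class $t$.

For the second sum, condition on the reports of the first $t-1$ rounds \emph{with the terms erased}. This determines all queries up to round $t$ and the extent of each earlier sweep. Given this information, the term $T$ of an old atom $\omega$ in layer $k$ has law proportional to $\mu_k$, subject to two kinds of constraints. First, $T\subseteq A_\omega$, where $A_\omega$ is the set of variables $i$ on which all queries that reported $\omega$ equal $a_i$. Second, $T$ is not satisfied by the other queries whose sweeps passed the layer and time of $\omega$.

Under the first constraint alone, each $i\in A_\omega$ belongs to $T$ independently with probability $1-e^{-2D_ks_i}$. The second constraint is an increasing event in $T$, while being satisfied by a given $y$ is a decreasing event. By Harris's inequality \cite{Har60},
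\[
\Pr[y\text{ satisfies }\omega]\le\exp\Big(-2\sum_{i\in A_\omega:\,y_i\ne a_i}s_i\Big).
\]
So, except with probability $2q^2e^{-L}$, whenever a query $y$ of round $t$ satisfies an old atom $\omega$, at most $Lb_t/2$ variables $i\in A_\omega$ of class $t$ have $y_i\ne a_i$. Only these variables can count $(y,\omega)$ in $V_i^{a_i}$, and at most $2q$ pairs are eligible. The second sum is therefore at most $qLb_t$ outside the exceptional event, and it is always at most $2qn$.
\end{proof}

\subsection{Finishing the proof of Lemma~\ref{lem:overlap}}

When $i$ is idle, let $X_{i,t}$ be the minimum of $n$ and the overlap after $t$ rounds. It is non-decreasing in $t$, and $X_{i,0}=0$. Let $\cC_{i,t}$ be the event that $X_{i,t'-1}\le b_{t'}/(10D)$ for all $t'\le t$.

\begin{lemma}\label{lem:step}
For $t\le r$, we have $\sum_i\E^{(i)}\big[\mathbf 1_{\cC_{i,t}}(X_{i,t}-X_{i,t-1})\big]=O(L^2qb_t)$.
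\end{lemma}
\begin{proof}
Let $i$ be idle. Condition on the other variables and on the record $\tau$ of the first $t-1$ rounds. This determines the event $\cC_{i,t}$ and the values of $\Gamma_{i,3}$ and $V_i^\alpha$, which we call $\Gamma(\tau)$ and $V^\alpha(\tau)$.

In a regular run, the set $R^+\cap R^-$ after round $t$ lies inside the set measured by $\Gamma(\tau)$. Given $\tau$, the atoms outside the swept region still form a Poisson process with intensity $\nu$. So at most $\Gamma(\tau)$ new atoms lie in this set in expectation. An old atom that is reported to its second side for the first time is counted by $V^+(\tau)$ or $V^-(\tau)$. By Lemma~\ref{lem:regular},
\begin{equation}\label{eq:inc}
\E^{(i)}\big[\mathbf 1_{\cC_{i,t}}(X_{i,t}-X_{i,t-1})\big]
\le\sum_{\alpha=\pm1}\E^{(i)}\big[\mathbf 1_{\cC_{i,t}}(\Gamma(\tau)+V^\alpha(\tau))\big]+n^{-17}.
\end{equation}

Now suppose the same record $\tau$ occurs in world $(s,\alpha)$ with $s=1/b_t$. The queries of round $t$ are the same. Each $\lambda_k(y)$ changes by a factor of at most $e^{Ds}\le2$, and plain atoms have intensity at least $\nu/2$. Hence $\Gamma_{i,6}\ge\Gamma(\tau)/2$.

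Next, let $(y,\omega)$ be counted by $V^\alpha(\tau)$. Then $\omega\in R^\alpha\setminus R^{-\alpha}$, so given $\tau$ it is plain with probability $e^{-2d(\omega)s}\ge1/2$. If it is plain, then $y$ satisfies it. It is still among the first two old atoms that $y$ satisfies, because marking only shrinks that set. Hence $\E[V_i^\alpha\mid\tau]\ge V^\alpha(\tau)/2$.

We always have $\Gamma(\tau)+V^\alpha(\tau)=O(Lq)\le n$. By Lemma~\ref{lem:lr}, the $\alpha$th summand in \eqref{eq:inc} is therefore at most
\[
2e^2\,\E\big[\Gamma_{i,6}+V_i^{a_i}\ \big|\ i\text{ has class $t$ and }a_i=\alpha\big]+2n^{-17},
\]
where the expectation is under $\Dno$. The conditioning event has probability $1/(4r)$. Summing over $i$ and $\alpha$ and applying Lemma~\ref{lem:class} completes the proof.
\end{proof}

The events $\cC_{i,t}$ decrease with $t$, and $b_t$ increases. So Lemma~\ref{lem:step} gives $\sum_i\E^{(i)}[\mathbf 1_{\cC_{i,t}}X_{i,t}]=O(L^2qb_t)$. For $t<r$, Markov's inequality then gives
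\[
\sum_i{\Pr}^{(i)}[\cC_{i,t}\setminus\cC_{i,t+1}]=O(DL^2qb_t/b_{t+1})=O(DL^2q/\rho).
\]
The event $\cC_{i,1}$ always holds, and $N_i\le\min\{X_{i,r},2q\}$. Therefore
\[
\sum_i\E^{(i)}[N_i]\le O(L^2qb_r)+2q\cdot O(DL^2q/\rho)=O(DL^2qb_r),
\]
because $q\le Q=\rho b_r$. This proves Lemma~\ref{lem:overlap}, and with it Theorem~\ref{thm:lower}.\qed

\appendix
\section{Proof of Lemma~\ref{lem:far}}\label{app:far}

With probability $1-o(1)$ there are at least $n/3$ data variables and at least $n/(4r)$ variables of class $1$. Fix such roles, and the orientations. For an atom $\omega$ of layer $1$, let $w_\omega$ be the fraction of points that satisfy $\omega$ and no other atom. Let $W=\sum_\omega w_\omega$.

Since $\E_x\ell(x)^2=\sum_is_i^2\le1$, at least $3/4$ of all points have $|\ell(x)|\le2$. For such a point, $\lambda_1(x)=e^{\ell(x)}$ and $\sum_{k>1}\lambda_k(x)=o(1)$. So it is counted in $W$ with probability at least $e^{2-e^2}-o(1)\ge1/250$, and $\E W\ge3/1000$. Also $w_\omega\le2^{-|T|}$, so
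\[
\E\sum_\omega w_\omega^2\le\sum_T\mu_1(T)4^{-|T|}=\prod_i\frac{3e^{-s_i}+e^{s_i}}4\le\exp\Big(-\frac14\sum_is_i\Big)\le e^{-\sqrt n/(16r)}.
\]

For a data variable $z$, let $W_z^\xi$ be the sum of $w_\omega$ over the atoms of layer $1$ with key $z$ and sign $\xi$. Terms contain no data variables, so the corresponding points are perfectly matched by direction-$z$ edges of sign $\xi$. These matchings are vertex-disjoint for different pairs $(z,\xi)$. For each $z$, a unate function must differ from $f$ at an endpoint of every edge in one of the two matchings. Hence the distance from $f$ to unateness is at least $\frac12\sum_z\min\{W_z^+,W_z^-\}$.

Given the skeleton, $W_z^\xi$ has mean $W/(4n)$ and variance at most $\sum_\omega w_\omega^2$. The expected distance is therefore at least
\[
(1-o(1))\cdot\frac12\cdot\frac n3\cdot\Big(\frac3{4000\,n}-2e^{-\sqrt n/(32r)}\Big)\ge10^{-4}.
\]
The distance never exceeds $1$, so it is at least $\eps_0=10^{-5}$ with probability at least $\eps_0$.\qed

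\end{document}
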